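\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\lsm}{\lesssim}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jj}{\mathbf j}
\newcommand{\Wa}{\mathsf W}
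\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Long range scattering with large data]{Modified wave operators and completeness for long range defocusing nonlinear Schr\"odinger equations with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $i\pd_tu+\frac12\Delta u=|u|^pu$ on $\R^d$ for every $d\ge1$ and $0<p\le2/d$. For $p<2/d$, Shen and Wu constructed modified wave operators for small, analytic, nonvanishing final data with bounded logarithmic gradient. We construct them in the whole range for a class of data of arbitrary size and finite regularity, which contains Gaussians and compactly supported functions. When $p>8/(5d+4)$, every Schwartz function is the final datum of a solution.

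We also treat arbitrary initial data with $\langle x\rangle u(0)\in L^2$. For all $0<p\le2/d$ the rescaled amplitude of the solution converges strongly. When $8/(5d)<p\le2/d$ the solution has modified scattering in $L^2$. In particular, large-data asymptotic completeness holds at the critical power in every dimension. The proofs rest on a modulated energy and on a virial inequality in the Wasserstein space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main theorems}

Let $d\ge1$. This paper concerns the large-time behavior of the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
i\pd_tu+\frac12\Delta u=|u|^pu,\qquad x\in\R^d,\qquad 0<p\le\frac2d .
\end{equation}
The equation is globally well posed in $L^2$ \cite{Tsu}. We call a global $L^2$ solution \emph{weighted} if $xu(0)\in L^2$. For these powers, nonzero solutions are not asymptotically free \cite{Str,Bar}. The free wave must be replaced by a profile $u_W$ with a nonlinear phase, where the final datum $W$ plays the role of the Fourier transform of the scattering state. There are three questions.
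\begin{itemize}
\item (Existence) Is a given $u_W$ the asymptotic profile of a solution?
\item (Uniqueness) Does $W$ determine this solution?
\item (Completeness) Is every solution asymptotic to some $u_W$?
\end{itemize}

Consider first the critical power $p=2/d$. For small data and $d\le3$, the final-state problem was solved by Ozawa \cite{Oza} and Ginibre-Ozawa \cite{GiO}, and completeness is due to Hayashi-Naumkin \cite{HN}. Large final data in one dimension were treated by Lindblad-Soffer \cite{LS} and Kawamoto-Mizutani \cite{KM1}. Recently Shen-Wu \cite{SW2} covered all $W\in H^r$, $r>d/2$, for $d\le3$ and both signs of the nonlinearity. Completeness for large data is known for the integrable equation $d=1$, by Deift-Zhou \cite{DZ}. Georgiev-Ozawa \cite{GO1} proved it for $d\le2$ under the a priori assumption $\|u(t)\|_\infty\lsm t^{-d/2}$; see \cite{GO2} for further results when $d=2$.

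For $p<2/d$, asymptotics for special classes of nonvanishing Cauchy data go back to Hayashi-Kaikina-Naumkin \cite{HKN}. For general data with $u(0)\in H^1$ and $xu(0)\in L^2$, Carles-Carrapatoso-Hillairet \cite{CCH} proved that the rescaled density converges weakly as a measure. Shen-Wu \cite{SW1} constructed modified wave operators for all $d\ge1$ and $0<p<2/d$, and found the profile for $p\le1/d$. Their data $W=e^\Psi$ are small, analytic and nonvanishing, and $\nabla\Psi$ is bounded. Kawamoto-Mizutani \cite{KM2} allowed large Sobolev data when $d=1$ and $4/\sqrt7<p<2$, and they expect $p>1$ to be the optimal range for their profile.

Here we remove smallness and analyticity from the theorem of \cite{SW1} for all $d$ and $p$. Nonvanishing and the bound on $\nabla\Psi$ are replaced by integrability conditions that allow zeros. We then prove completeness for all weighted solutions when $8/(5d)<p\le2/d$.

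\subsection{Main results}
As in \cite{SW1}, define the ray profile $a$ by
\[
u(t,x)=\frac1{(it)^{d/2}}e^{\frac{i|x|^2}{2t}}a\Big(t,\frac xt\Big),
\qquad\text{and set}\qquad \al:=\frac{dp}2\in(0,1],\quad M:=\Big\lfloor\frac1\al\Big\rfloor .
\]
Let $\Lambda(t)=t^{1-\al}/(1-\al)$ if $\al<1$, and $\Lambda(t)=\log t$ if $\al=1$. On $\{W\ne0\}$, put $V_0=|W|^p$ and $\Phi_0=\Lambda V_0$. For $n\ge1$, as far as the regularity of $|W|$ allows, solve
\begin{equation}\label{eq:rec}
\begin{aligned}
\pd_tV_n&=t^{-2}\sum_{j+l=n-1}\Big(\nabla\Phi_j\cdot\nabla V_l+\frac p2V_l\Delta\Phi_j\Big),\\
\pd_t\Phi_n&=t^{-\al}V_n+\frac1{2t^2}\sum_{j+l=n-1}\nabla\Phi_j\cdot\nabla\Phi_l .
\end{aligned}
\end{equation}
We take the unique primitives for which $t^{n\al}V_n$ and $t^{(n+1)\al-1}\Phi_n$ are polynomials in $\log t$, the latter without constant term if $(n+1)\al=1$. The profile is
\[
\Phi_W:=\sum_{n=0}^{M-1}\Phi_n,\qquad
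u_W(t,x):=\frac1{(it)^{d/2}}e^{\frac{i|x|^2}{2t}}\,W\Big(\frac xt\Big)e^{-i\Phi_W(t,\frac xt)} .
\]
For $p>1/d$ we have $\Phi_W=\Lambda|W|^p$, the ODE-type phase. For $p\le1/d$, $\Phi_W$ is the nondecaying part of the Fuchsian phase of \cite{SW1}.

\begin{defn}[Final data]\label{def:data}
Let $\la:\R^d\to[0,1]$ be Lipschitz and $\Omega=\{\la>0\}$. Let $W\in H^1\cap L^\infty$ vanish outside $\Omega$ and nowhere in $\Omega$.
\begin{enumerate}
\item $W$ is \emph{admissible} if $|W|\in C^{2M+3}(\Omega)$, $|\nabla^j|W||\lsm\la^{-j}|W|$ for $j\le2M+3$, and, for some $\ep>0$,
\begin{equation}\label{eq:adm}
\la^{-1-\ep}|W|+\la^{1-\frac2\al-\ep}|W|^{1+\frac2d}\in L^2(\Omega).
\end{equation}
\item $W$ is \emph{regular} if $W\in C^N(\Omega)$, $|\nabla^jW|\lsm\la^{-j}|W|$ for $j\le N$, and $\la^{-N}W\in L^2(\Omega)\cap L^\infty(\Omega)$. Here $N=N(d,p)$ is a large integer fixed in Section \ref{sec:uniq}.
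\end{enumerate}
\end{defn}

The function $\la$ is the length scale on which $W$ varies. Regular data are admissible, and neither notion restricts the size of $W$.

\begin{thm}[Modified wave operators]\label{thm:wave}
Let $d\ge1$ and $0<p\le2/d$.
\begin{enumerate}
\item If $W$ is admissible, there are a weighted solution $u$ of \eqref{eq:nls} and $\delta>0$ such that
\begin{equation}\label{eq:conv}
\|u(t)-u_W(t)\|_{L^2}\lsm t^{-\delta},\qquad t\ge1 .
\end{equation}
\item If $p>4/(3d)$, the same holds for every $W\in H^1\cap L^\infty$ such that $|W|^{1+p/2}\in H^r$ for some $r>\frac4{dp}-1$.
\item If $W$ is regular, there is exactly one weighted solution such that
\begin{equation}\label{eq:class}
\big\|e^{i\Phi_W(t)}a(t)-W\big\|_{H^1}\to0,\qquad t\to\infty .
\end{equation}
It satisfies \eqref{eq:conv} and defines the modified wave operator $W\mapsto u(0)$.
\end{enumerate}
\end{thm}

The following cases are verified in Appendix \ref{app}.

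\begin{cor}\label{cor:ex}
Let $d\ge1$ and $0<p\le2/d$.
\begin{enumerate}
\item Every $W=e^\Psi\in L^2$ with $\nabla\Psi\in C^{N-1}_b$ is regular.
\item Let $f$ be a Schwartz function and $m\ge1$. Then $W=|f|^{m-1}f$ is admissible if $p>8/(3d+2m(d+2))$, and regular if $m\ge N+1$. In particular, if $p>8/(5d+4)$, then \eqref{eq:conv} has a weighted solution for every Schwartz function $W$.
\item If $\frac4{dp}-1<r<\min\{2,\frac{3+p}2\}$, then \eqref{eq:conv} has a weighted solution for every $W\in H^r\cap L^\infty$.
\end{enumerate}
\end{cor}

\begin{remark}[Comparison with earlier results]
The data of \cite{SW1} belong to case (1). The solutions constructed there have the form $a=We^{-i\Phi_W}e^{Y}$ with $Y\to0$ in $W^{1,\infty}$, so they coincide with ours. (For $p>1/d$, the normalization of $\Lambda$ in \cite{SW1} amounts to replacing $W$ by $We^{i|W|^p/(1-\al)}$.) Case (2) contains Gaussians and compactly supported data for every $p$. For $d=1$ it gives existence for all Schwartz data when $p>8/9$, which contains the range $1<p<2$ anticipated in \cite{KM2}. For $d=1$ and $p>4/3$, case (3) needs only $W\in H^r$ with $r>4/p-1$, which is less than in \cite{KM2}. For $p=2/d$ it applies in every dimension with any $r>1$.
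\end{remark}

Our second theorem concerns the initial-value problem.

\begin{thm}[Completeness]\label{thm:comp}
Let $d\ge1$ and $0<p\le2/d$, and let $u$ be any weighted solution of \eqref{eq:nls}.
\begin{enumerate}
\item There is $A\in L^2\cap L^{p+2}$ such that $|a(t)|\to A$ in $L^2\cap L^{p+2}$. For $0<\beta<\min\{\al,\frac{2-\al}3\}$ and $t\ge1$,
\begin{equation}\label{eq:amp}
\big\||a(t)|^{1+\frac p2}-A^{1+\frac p2}\big\|_{L^2}^2+t^{\al-2}\|(x+it\nabla)u(t)\|_{L^2}^2\lsm t^{-\beta}.
\end{equation}
\item If $8/(5d)<p\le2/d$, there is a unique $W\in L^2$ such that
\[
\|u(t)-u_W(t)\|_{L^2}\to0,\qquad t\to\infty .
\]
\end{enumerate}
\end{thm}

\begin{remark}[Scope]
For $p\le1/d$ the range of $\beta$ is optimal up to the endpoint. Indeed, the solutions with nonzero regular final data have $\|(x+it\nabla)u\|_2=\|\nabla a\|_2\sim t^{1-\al}$.

Three questions are not settled here. The first is existence for data with zeros of low order when $p\le8/(5d+4)$. The second is uniqueness for data that are not regular; in their settings, \cite{KM1,KM2,SW2} do prove uniqueness. The third is the asymptotic phase of a general weighted solution when $p\le8/(5d)$. Unlike \cite{SW1,SW2}, our proofs need the defocusing sign.
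\end{remark}

\subsection{Main ideas}
After the pseudo-conformal transformation, the equation has the coupling constant $g(s)=s^{\al-2}$, where $s=1/t$. Although $g$ is not integrable at $s=0$, it is decreasing, and the sound speed $\sqrt g$ is integrable.
\begin{itemize}
\item \emph{(A modulated energy replaces analyticity).} We compare the solution with an approximate compressible Euler flow, using the modulated energy known from semiclassical limits \cite{Bre,LZ,AC}. The only nonintegrable term in its derivative has a good sign. An energy bound reduces the size of the remaining nonlinearity from $g$ to $\sqrt g$. The good sign was exploited in \cite{KM1,KM2} for the linearized equation in one dimension. The nonlinear functional needs no $L^\infty$ bound and no Taylor expansion at vacuum. The recursion \eqref{eq:rec} follows Ginibre-Velo \cite{GV} and \cite{SW1}, and the solution is obtained by compactness, as in \cite{Nak,KM2}.
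\item \emph{(A virial inequality in the Wasserstein space gives completeness).} The pseudo-conformal law dissipates only kinetic energy. To show that the excess potential energy is dissipated too, we differentiate twice in time the Moreau-Yosida envelope \cite{JKO,AGS} of the potential energy. The pressure term is handled by McCann's displacement convexity \cite{McC}. The key point is that the quantum pressure also has a good sign (Lemma \ref{lem:jko}). We obtain this by differentiating the Monge-Amp\`ere equation twice, a device used for other purposes in \cite{Kol,Cou}. Similar Lyapunov functionals are familiar for damped second-order gradient flows; see \cite{SBC,Mon}.
\end{itemize}

\section{Preliminaries}

\subsection{Notation}
Implicit constants may depend on $d$, $p$ and the data, but not on time. The exponent $\delta\in(0,\al/2]$ may decrease from line to line. The time $s_0\in(0,1)$ is small, and $L$ denotes any fixed power of $1+|\log s|$. We write $\|\cdot\|_q$ for the $L^q$ norm, $C_b^j$ for the functions with $j$ bounded continuous derivatives, and $\cN(z)=|z|^pz$. Note that $p\le2$ and $H^1\subset L^{p+2}$. Set
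\[
F(\rho)=\frac2{p+2}\rho^{1+\frac p2},\qquad F^*(U)=\frac p{p+2}U_+^{1+\frac2p},\qquad P(\rho)=\int F(\rho).
\]
Thus $F^*$ is the Legendre transform of $F$ on $[0,\infty)$.

\subsection{The pseudo-conformal equation}
Let $v(s)=\overline{a(1/s)}$ and $g(s)=s^{\al-2}$. Then \eqref{eq:nls} becomes
\begin{equation}\label{eq:v}
i\pd_sv+\frac12\Delta v=g|v|^pv .
\end{equation}
We use the following standard facts; see \cite[Chapters 4 and 7]{Caz} and \cite[Section 1.2]{KM2}. The solution $u$ is weighted if and only if $v\in C((0,\infty);H^1)$, and then $\|\nabla v(s)\|_2=\|(x+it\nabla)u(t)\|_2$. Any $H^1$ datum at a positive time generates such a solution $v$, which is unique among solutions locally bounded in $H^1$. Set
\[
\rho=|v|^2,\quad \jj=\im(\bar v\nabla v),\quad \Pi=\re(\nabla\bar v\otimes\nabla v),\quad K=\tfrac12\|\nabla v\|_2^2 .
\]
Then $\int\rho$ is constant, $\rho\Pi=\jj\otimes\jj+\frac14\nabla\rho\otimes\nabla\rho$, and
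\begin{gather}
\pd_s\rho+\dv\jj=0,\qquad \pd_s\jj+\dv\Pi+\frac p2g\nabla F(\rho)=\frac14\nabla\Delta\rho,\label{eq:hydro}\\
(K+gP(\rho))'=g'P(\rho).\label{eq:energy}
\end{gather}

\subsection{The relative potential energy}
For $\rho,U\ge0$ let
\[
H(\rho,U)=F(\rho)-U\rho+F^*(U)\ge0 .
\]

\begin{lem}\label{lem:H}
Let $z,\sigma\ge0$, $U=\sigma^p$, $H=H(z^2,U)$ and $\xi\in\R$. Then
\begin{gather}
H\sim(z+\sigma)^p(z-\sigma)^2\sim(z^{1+\frac p2}-\sigma^{1+\frac p2})^2\sim\frac{F(z^2)+F(\sigma^2)}2-F\Big(\frac{z^2+\sigma^2}2\Big),\label{eq:H1}\\
|z^p-\sigma^p|(z+\sigma)\lsm(z+\sigma)^{\frac p2}H^{\frac12},\label{eq:H2}\\
\xi(z^2-\sigma^2)\le H+C(U+|\xi|)^{\frac2p-1}\xi^2 .\label{eq:H3}
\end{gather}
\end{lem}

\begin{proof}
The quantities in \eqref{eq:H1} are continuous and homogeneous of degree $p+2$. On the segment $z+\sigma=1$ they vanish only at $z=\sigma$, and exactly to second order. This proves \eqref{eq:H1}. Next, \eqref{eq:H2} follows from $|z^p-\sigma^p|\lsm(z+\sigma)^{p-1}|z-\sigma|$. Finally,
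\[
\xi(z^2-\sigma^2)-H\le F^*(U+\xi)-F^*(U)-(F^*)'(U)\xi,
\]
and Taylor's formula gives \eqref{eq:H3}, since $2/p\ge1$.
\end{proof}

By \eqref{eq:H1}, \eqref{eq:H2} and H\"older's inequality, if $\|b\|_{p+2}$ and $\int H(|b|^2,U)$ are bounded, then so is $\|U^{1/p}\|_{p+2}$, and
\begin{equation}\label{eq:H4}
\|(|b|^p-U)b\|_{\frac{p+2}{p+1}}\lsm\Big(\int H(|b|^2,U)\Big)^{1/2}.
\end{equation}

\subsection{A positive mollifier}
Let $\gamma(y)=c\langle y\rangle^{-d-4}$ have integral one, and let $f_\ell=\ell^{-d}\gamma(\cdot/\ell)*f$. All derivatives of $\gamma$ and of $y\cdot\nabla\gamma$ are $O(\gamma)$. Hence
\begin{equation}\label{eq:m1}
|\nabla^jf_\ell|+|\nabla^j\ell\pd_\ell f_\ell|\lsm_j\ell^{-j}f_\ell\qquad\text{if }f\ge0 .
\end{equation}
Since $\gamma$ is even and has a finite second moment, Plancherel's theorem gives, for $0\le r\le2$ and $j\ge0$,
\begin{equation}\label{eq:m2}
\|f-f_\ell\|_2+\ell^j\|\nabla^j\ell\pd_\ell f_\ell\|_2+\ell^{j+2}\|\nabla^{j+2}f_\ell\|_2\lsm_j\ell^r\|f\|_{\dot H^r}.
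\end{equation}
Also $\|f-f_\ell\|_q\lsm\ell\|\nabla f\|_q$ for $1\le q\le\infty$.

\section{Existence for large final data}\label{sec:ex}

\subsection{The modulated energy}
Throughout this subsection,
\begin{equation}\label{eq:reg}
\phi,U\in C^1((0,s_0];C^3_b)\text{ are real},\qquad U\ge0,\qquad\sigma:=U^{1/p}\in C((0,s_0];L^2).
\end{equation}
The residuals of this pair in the Euler system are
\[
R_1=\pd_s\phi+\frac12|\nabla\phi|^2+gU,\qquad R_2=\pd_sU+\nabla\phi\cdot\nabla U+\frac p2U\Delta\phi .
\]
Let $\Theta=|\nabla\Delta\phi|+|R_1|+|\nabla R_1|$, and let $\cT$ be the skew-symmetric operator $\nabla\phi\cdot\nabla+\frac12\Delta\phi$. If $v$ solves \eqref{eq:v}, then $b=e^{-i\phi}v$ solves
\begin{equation}\label{eq:b}
\pd_sb=-\cT b-iR_1b-i\Big[-\frac12\Delta b+g(|b|^p-U)b\Big].
\end{equation}

\begin{lem}\label{lem:id}
Let $v$ be an $H^1$ solution, $H=H(|b|^2,U)$ and $E=\frac12\|\nabla b\|_2^2+g\int H$. Then
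\begin{equation}\label{eq:id}
\begin{aligned}
E'={}&-\frac{2-\al}sg\int H-g\int R_2(|b|^2-\sigma^2)-\int\nabla^2\phi:\re(\nabla\bar b\otimes\nabla b)\\
&-\frac p2g\int H\Delta\phi-\frac12\int\nabla\Delta\phi\cdot\re(\bar b\nabla b)-\int\nabla R_1\cdot\im(\bar b\nabla b).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
We have
\[
E=K+gP(\rho)-\int\nabla\phi\cdot\jj+\int\Big(\frac12|\nabla\phi|^2-gU\Big)\rho+g\int F^*(U).
\]
By \eqref{eq:hydro} and \eqref{eq:energy}, $E$ is $C^1$, and $E'(s)$ is an explicit continuous function of $v(s)\in H^1$. The same is true of the right side of \eqref{eq:id}. It therefore suffices to compute with $v(s)$ in the Schwartz class.

The derivative of $g$ gives the first term. The bracket in \eqref{eq:b} is $\delta E/\delta\bar b$, so it does not contribute. The terms $-\cT b-iR_1b$, acting on $\frac12\|\nabla b\|_2^2$, give the three integrals containing $\nabla b$. They change $|b|^2$ at the rate $-\dv(|b|^2\nabla\phi)$. Since $\rho\pd_\rho H+\frac p2U\pd_UH=(1+\frac p2)H$, the resulting rate of change of $H$, including that due to $U$, is
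\[
-\nabla\phi\cdot\nabla H-\Big(1+\frac p2\Big)H\Delta\phi+R_2(\sigma^2-|b|^2).
\]
Integrating it gives the two remaining terms.
\end{proof}

\begin{defn}\label{def:flow}
A pair \eqref{eq:reg} is an \emph{approximate flow} for $W\in H^1$ if there are functions $\widetilde U\gtrsim U$ and $0\le\zeta\lsm1$ of $(s,y)$, and a family $B(s)\in H^1$, such that
\begin{gather}
|\nabla\phi|+|\nabla^2\phi|\lsm s^{\delta-1},\qquad\Theta\lsm s^{\delta-1}\sqrt{gU}\,\zeta,\qquad s|R_2|\lsm\widetilde U\zeta,\label{eq:A1}\\
g\int\widetilde U^{1+\frac2p}\zeta^2\lsm s^\delta,\label{eq:A2}\\
\|B(s)-\overline W\|_{H^1}+g\int H(|B|^2,U)\to0\qquad\text{as }s\to0 .\label{eq:A3}
\end{gather}
\end{defn}

\begin{prop}\label{prop:ex}
If $(\phi,U)$ is an approximate flow for $W$, then \eqref{eq:v} has an $H^1$ solution such that $b=e^{-i\phi}v$ satisfies $\|b(s)-\overline W\|_2\lsm s^\delta$ and $b(s)\to\overline W$ in $H^1$ as $s\to0$.
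\end{prop}

\begin{proof}
Consider first any $H^1$ solution. Since $U(|b|-\sigma)^2\lsm H$, the bounds \eqref{eq:A1} and \eqref{eq:A2} give
\begin{equation}\label{eq:Thb}
\|\Theta b\|_2\le\|\Theta\sigma\|_2+\|\Theta(|b|-\sigma)\|_2\lsm s^{\delta-1}(1+E^{1/2}).
\end{equation}
By \eqref{eq:H3} with $\xi=-sR_2$, and by \eqref{eq:A2},
\[
-g\int R_2(|b|^2-\sigma^2)\le\frac gs\int H+Cs^{\delta-1}.
\]
As $2-\al\ge1$, the first term on the right is absorbed in \eqref{eq:id}. Hence
\begin{equation}\label{eq:gron}
E'\le Cs^{\delta-1}(1+E).
\end{equation}

Let $s_n\downarrow0$, and let $v_n$ be the solution with $b_n(s_n)=B(s_n)$. By \eqref{eq:A3} and \eqref{eq:gron}, the energies $E_n$ are uniformly bounded on $[s_n,s_0]$, and
\begin{equation}\label{eq:En}
\limsup_{n\to\infty}E_n(s)\le\tfrac12\|\nabla W\|_2^2+Cs^\delta .
\end{equation}
In particular $b_n$ is bounded in $H^1$ and $\int H(|b_n|^2,U)\lsm1/g$. Now \eqref{eq:b}, \eqref{eq:Thb} and \eqref{eq:H4} give
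\begin{equation}\label{eq:dsb}
\|\pd_sb_n\|_{H^{-1}}\lsm s^{\delta-1}+\sqrt g\lsm s^{\delta-1}.
\end{equation}
By the Arzel\`a-Ascoli and Rellich theorems, a subsequence of $b_n(s)$ converges for every $s\in(0,s_0]$, weakly in $H^1$ and strongly in $L^{p+2}_{\rm loc}$. If $b$ is the limit, then $v=e^{i\phi}b$ solves \eqref{eq:v} and is locally bounded in $H^1$. By uniqueness it extends to a solution in $C((0,\infty);H^1)$.

Integrating \eqref{eq:dsb} gives $\|b(s)-\overline W\|_{H^{-1}}\lsm s^\delta$, and interpolation with the $H^1$ bound gives the $L^2$ estimate. Finally, \eqref{eq:En} yields $\limsup_{s\to0}\|\nabla b(s)\|_2\le\|\nabla W\|_2$. So the convergence is strong in $H^1$.
\end{proof}

Write $\phi_W(s)=\Phi_W(1/s)$. To prove \eqref{eq:conv}, it now suffices to find an approximate flow with
\begin{equation}\label{eq:phase}
\|(e^{i\phi}-e^{i\phi_W})W\|_2\lsm s^\delta .
\end{equation}

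\subsection{Admissible data}\label{ss:adm}

\begin{proof}[Proof of Theorem \ref{thm:wave}(1)]
\emph{Step 1: the scales.} Replacing $\la$ by a comparable function, we may assume that it is smooth on $\Omega$, with $\la\le1$ and $|\nabla^j\la|\lsm_j\la^{1-j}$. For instance, take a small multiple of the regularized distance \cite[Chapter VI]{Ste} from $(y,0)$ to $\{(y',z):|z|\ge\la(y')\}\subset\R^{d+1}$. On $\Omega$ let
\[
V=|W|^p,\qquad Z=V\la^{-2},\qquad\omega=\la^{-2}+Z^{1/\al}.
\]
Condition \eqref{eq:adm} says that $\la^{1-\ep}\omega W\in L^2$. Since $1\le\omega\lsm\la^{-2/\al}$, we may decrease $\ep$ so that
\[
\la\omega^{1+\ep}W\in L^2,\qquad2\ep\le\al,\qquad1+\ep\le(M+1)\al .
\]
We write $f=\mathcal O(h)$ if $|\nabla^jf|\lsm h\la^{-j}$ for all available derivatives. Thus $V=\mathcal O(V)$ and $\omega=\mathcal O(\omega)$.

\emph{Step 2: the truncated expansion.} Regard $V_n$ and $\phi_n=\Phi_n$ as functions of $s$. Their coefficients involve at most $2n$ derivatives of $V$, and induction in \eqref{eq:rec} shows that these coefficients are $\mathcal O(VZ^n)$. Hence
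\begin{equation}\label{eq:coef}
V_n,\ s\pd_sV_n=\mathcal O\big(LV(s^\al Z)^n\big),\qquad\phi_n,\ s\pd_s\phi_n=\mathcal O\big(Ls^{\al-1}V(s^\al Z)^n\big).
\end{equation}
Let $\phi^\sharp=\sum_{n\le M}\phi_n$ and $V^\sharp=\sum_{n\le M}V_n$. By \eqref{eq:rec}, only products with indices $j+l\ge M$ remain in the residuals of this pair. So, where $s^\al Z\le1$,
\begin{equation}\label{eq:res}
R_1^\sharp=\mathcal O\big(LgV(s^\al Z)^{M+1}\big),\qquad sR_2^\sharp=\mathcal O\big(LV(s^\al Z)^{M+1}\big).
\end{equation}

\emph{Step 3: the cutoff.} Let $\eta=\ep/4$, $\xi=s^{1-\eta}\omega$ and $\zeta=\min\{\xi,1\}$, with $\zeta=1$ outside $\Omega$. Fix a smooth $\chi_1:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\chi=\chi_1(\xi)^6,\quad\phi=\chi\phi^\sharp,\quad U=\chi V^\sharp,\quad\widetilde U=V,\quad B=\overline W\Big(1+\chi\frac{V^\sharp-V}V\Big)^{1/p}.
\]
On $\{\xi\le2\}$ we have
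\[
s\la^{-2}\le s^\eta\xi,\qquad s^\al Z\le(s^\eta\xi)^\al,\qquad V^\sharp/V-1=\mathcal O(s^\delta).
\]
In particular $\chi(s)$ vanishes near $\pd\Omega$, and the extensions of $\phi$ and $U$ by zero satisfy \eqref{eq:reg}. The first three derivatives of $\chi_1^6$ are $O(\chi_1^3)$, and $\xi,s\pd_s\xi=\mathcal O(\xi)$. Therefore
\begin{gather*}
|\nabla^j\phi|\lsm\chi^{\frac12}Ls^{\al-1}V\la^{-j}\quad(j\le3),\\
|R_1|+\la|\nabla R_1|\lsm\chi^{\frac12}LgV\zeta,\qquad s|R_2|\lsm V\zeta .
\end{gather*}
For the residuals we used \eqref{eq:res} where $\xi\le1$, and estimated each term by \eqref{eq:coef} where $1\le\xi\le2$. On $\{\xi\le2\}$ it follows that $s|\nabla\phi|+s|\nabla^2\phi|\lsm Ls^\al Z\lsm s^\delta$. Using $s\la^{-2}\lsm\zeta$, we also get
\[
s\Theta\lsm\chi^{\frac12}Ls^{\al-1}V\la^{-1}\zeta=L(s^\al Z)^{\frac12}\sqrt{g\chi V}\,\zeta\lsm s^\delta\sqrt{gU}\,\zeta .
\]
This proves \eqref{eq:A1}.

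Next, $gV=s^{-2}\la^2s^\al Z\le s^{-2}\la^2\xi^\al$ and $\xi^\al\zeta^2\le\xi^{2+2\ep}$. Hence
\[
g\int V^{1+\frac2p}\zeta^2\le s^{-2+(1-\eta)(2+2\ep)}\|\la\omega^{1+\ep}W\|_2^2\lsm s^\ep,
\]
which is \eqref{eq:A2}. Since $|B|^p=U$ where $\xi\le1$, we have $H(|B|^2,U)\lsm V^{1+2/p}\zeta^2$. Moreover $\|B-\overline W\|_{H^1}\lsm s^\delta(\|W\|_{H^1}+\|W/\la\|_2)$. So \eqref{eq:A3} holds.

It remains to check \eqref{eq:phase}. Where $\xi\le1$,
\[
|\phi-\phi_W|=|\phi_M|\lsm Ls^{-1}\la^2(s\omega)^{(M+1)\al}\le Ls^\ep\la\omega^{1+\ep}.
\]
On the other hand, $\int_{\xi\ge1}|W|^2\le s^{1-\eta}\int\omega|W|^2\lsm s^{1-\eta}$, because $\omega\le\la^2\omega^2$.
\end{proof}

\subsection{Sobolev data}

\begin{proof}[Proof of Theorem \ref{thm:wave}(2)]
Here $\al>2/3$, so we may assume that $(2-\al)/\al<r\le2$, and also that $W\ne0$. Choose $\eta$ with $(2-\al)/(2r)<\eta<\al/2$, and set
\[
f=|W|^{1+\frac p2},\quad\ell=s^\eta,\quad U=\widetilde U=f_\ell^{\frac{2p}{p+2}},\quad\phi=\Lambda(1/s)U,\quad B=\overline W .
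\]
Then $s^\al\ell^{-2}+g\ell^{2r}\lsm s^\delta$, $s\le\ell^2$ and $U\lsm1$. Condition \eqref{eq:reg} follows from \eqref{eq:m1} and $f\in L^{4/(p+2)}$. Let
\[
\zeta=\frac1{f_\ell}\sum_{j=0}^1\Big(\ell^j|\nabla^j\ell\pd_\ell f_\ell|+\ell^{j+2}|\nabla^{j+2}f_\ell|\Big)+\frac{\ell^2|\nabla f_\ell|^2}{f_\ell^2},
\]
which is bounded by \eqref{eq:m1}. An integration by parts gives
\[
\int\frac{(\pd_jf_\ell)^4}{f_\ell^2}=3\int\frac{(\pd_jf_\ell)^2}{f_\ell}\,\pd_j^2f_\ell ,
\]
so $\||\nabla f_\ell|^2/f_\ell\|_2\lsm\|\nabla^2f_\ell\|_2$. By \eqref{eq:m2}, $\|f_\ell\zeta\|_2+\|f-f_\ell\|_2\lsm\ell^r$. In view of $U^{1+2/p}=f_\ell^2$ and \eqref{eq:H1}, this gives \eqref{eq:A2} and \eqref{eq:A3}.

The chain rule yields $\ell|\nabla U|\lsm U\zeta^{1/2}$ and
\[
\ell^2|\nabla^2U|+\ell^3|\nabla^3U|+s|\pd_sU|+s\ell|\nabla\pd_sU|\lsm U\zeta .
\]
We have $\Lambda\lsm Ls^{\al-1}$ and $R_1=\Lambda\pd_sU+\frac12\Lambda^2|\nabla U|^2$. Thus $|\nabla\phi|+|\nabla^2\phi|\lsm s^{\delta-1}$, $s|R_2|\lsm U\zeta$, and
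\[
s\Theta\lsm Ls^{\al-1}\ell^{-1}U\zeta\lsm s^\delta\sqrt{gU}\,\zeta .
\]
This is \eqref{eq:A1}. Finally, \eqref{eq:H2} and \eqref{eq:A3} give
\[
\|(\phi-\phi_W)W\|_2=\Lambda\|(U-|W|^p)W\|_2\lsm\Lambda g^{-1/2}\lsm Ls^{\al/2},
\]
which implies \eqref{eq:phase}.
\end{proof}

\section{Uniqueness for regular final data}\label{sec:uniq}

Let $W$ be regular, and keep the notation of Steps 1 and 2 in Section \ref{ss:adm}. Fix $J$ such that $(J-1)\min\{p,1\}\ge6$. Below we choose a small $\eta>0$ and then a large $N$, both depending only on $d$ and $p$.

Since $V\lsm\la^{pN}$, no cutoff is needed. The functions $W$, $\phi_n$, $V_n$, extended by zero, have as many bounded derivatives as we need, and $Z$ is bounded. Throughout this section let
\[
\phi=\phi^\sharp,\qquad U=V^\sharp,\qquad B_0=\overline W(U/V)^{1/p},\qquad\cD=\pd_s+\cT .
\]
By \eqref{eq:coef} and \eqref{eq:res} we have $U/V-1=\mathcal O(Ls^\al)$, $s|R_2|\lsm sV$, and
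\[
s\Theta\lsm Ls^\al V\la^{-3}\lsm Ls^{1+\frac\al2}\sqrt{gU}.
\]
Hence $(\phi,U)$ is an approximate flow, with $\zeta=s$, $\widetilde U=V$ and $B=B_0$. Moreover $\phi-\phi_W=\phi_M=O(s^\delta)$ in $W^{1,\infty}$. So \eqref{eq:class} is equivalent to
\begin{equation}\label{eq:class2}
b=e^{-i\phi}v\to\overline W\quad\text{in }H^1\text{ as }s\to0 .
\end{equation}
Proposition \ref{prop:ex} gives a solution satisfying \eqref{eq:class} and \eqref{eq:conv}. We now show that it is unique.

\subsection{An accurate approximate solution}
Given a function $B$, define $Q$, $\vartheta$ and $\cR$ by
\begin{equation}\label{eq:B}
Q=g(|B|^p-U)+R_1,\qquad\cD B+iQB=\vartheta B,\qquad\cR=i\vartheta B+\frac12\Delta B .
\end{equation}
Thus $\cR$ is the error of $B$ in \eqref{eq:b}.

\begin{lem}\label{lem:B}
There is $B\in C((0,s_0];H^3)\cap C^1((0,s_0];H^1)$ such that $|B|\sim|W|$, $B\to\overline W$ in $H^1$, the functions $|B|^p$ and $|B|^{p-2}B^2$ belong to $C^1((0,s_0];C_b^3)$, and
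\begin{equation}\label{eq:Bb}
\|\cR\|_{H^1}\lsm s^J,\qquad\|\nabla Q\|_\infty+\|\vartheta\|_\infty+\sqrt g\,\big\||B|^{\frac p2}\vartheta\big\|_\infty\lsm s^{\delta-1}.
\end{equation}
\end{lem}

\begin{proof}
For $B=B_0e^Y$ we have $\cR=iB(\pd_sY-\cF(Y))$ on $\Omega$, where
\begin{align*}
\cF(Y)={}&\cF(0)-\nabla\phi\cdot\nabla Y+\frac i2\Big(\Delta Y+\nabla Y\cdot\nabla Y+2\frac{\nabla B_0}{B_0}\cdot\nabla Y\Big)-igU(e^{p\re Y}-1),\\
\cF(0)={}&-\frac{\cD B_0}{B_0}+\frac i2\frac{\Delta B_0}{B_0}-iR_1,\qquad\frac{\cD B_0}{B_0}=\frac{R_2}{pU}-i\nabla\phi\cdot\im\frac{\nabla W}W .
\end{align*}
Write $f\prec s^\mu$ if $f$, together with the finitely many spatial derivatives needed below, is $O(s^{\mu-C\eta})$ on $\{\la\ge s^\eta\}$, with $C$ depending only on $d$ and $p$. This region grows as $s$ decreases, so such bounds can be integrated in time from $0$. Write $[Y]\prec s^\mu$ if $\re Y\prec s^\mu$ and $\im Y\prec\sqrt g\,s^\mu$.

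By \eqref{eq:coef} and \eqref{eq:res}, $[\cF(0)]\prec1$. If $[Y],[Y']\prec s$ and $[Y-Y']\prec s^\mu$, then
\[
[\cF(Y)-\cF(Y')]\prec\sqrt g\,s^\mu=s^{\mu-1+\frac\al2}.
\]
Indeed, the transport term has a real coefficient of size $s^{\al-1}\le\sqrt g$. The dispersive term is controlled by $Y-Y'\prec\sqrt g\,s^\mu$. The last term is imaginary and depends only on $\re Y$; this is the triangular structure observed in \cite{SW1}.

Let $Y_0=0$ and $Y_{n+1}=\int_0^s\cF(Y_n)$. By induction, $[\pd_s(Y_{n+1}-Y_n)]\prec s^{n\al/2}$ and $[Y_n]\prec s$. Fix $n$ with $n\al/2\ge J+2$. Then
\[
\pd_sY_n-\cF(Y_n)\prec s^{J+1}.
\]
Fix $\eta$ so small that all losses $C\eta$ in this proof are below $\al/4$. Set
\[
Y=\chi_1(2s^\eta/\la)\,Y_n,\qquad B=B_0e^Y .
\]
On all of $\R^d$, the functions $Y$ and $s\pd_sY$ are $O(s^{\al/4})$ with their derivatives, and $\re Y=O(s^{1-\al/4})$ with its derivatives. Hence $\|Q\|_{W^{1,\infty}}\lsm s^{\delta-1}$. Since
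\[
\vartheta=\frac{\cD B_0}{B_0}+\pd_sY+\nabla\phi\cdot\nabla Y+iQ,
\]
we also get $|\vartheta|+\la|\nabla\vartheta|\lsm s^{\delta-1}$ on $\Omega$. We put $\vartheta=0$ outside $\Omega$.

Where $\la\ge2s^\eta$ we have $\cR/B\prec s^{J+1}$, and so $\vartheta=\frac i2\Delta B/B-i\cR/B\prec1$. This gives \eqref{eq:Bb} in that region. Where $\la\le2s^\eta$ we have
\[
|\cR|+|\nabla\cR|\lsm s^{-1}\la^{-3}|W|\lsm s^{\eta(N-3)-1}\la^{-N}|W|,\qquad|B|^{\frac p2}\lsm s^{\eta Np/2},
\]
which gives \eqref{eq:Bb} there if $N$ is large. The remaining assertions follow from the formula for $B$ and from $\la^{-N}W\in L^2\cap L^\infty$.
\end{proof}

\subsection{Energy estimates around the approximate solution}
Let
\[
G_1(B,w)=H(|B+w|^2,|B|^p),\qquad G_2(B,w)=p|B|^{p-2}(\re\bar Bw)^2 .
\]
Then $\pd_{\bar w}G_1=(|B+w|^p-|B|^p)(B+w)$, and $\pd_{\bar w}G_2$ is its linearization at $w=0$. If $b$ solves \eqref{eq:b}, then $w=b-B$ solves
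\begin{equation}\label{eq:w}
\pd_sw=-\cT w-iQw-i\Big[-\frac12\Delta w+g\,\pd_{\bar w}G(B,w)\Big]+i\cR
\end{equation}
with $G=G_1$. The linearized equation is \eqref{eq:w} with $G=G_2$ and without $\cR$. Let $\mathcal U(s,s')$ be its real-linear propagator.

\begin{lem}\label{lem:w}
If $b$ satisfies \eqref{eq:class2}, then $\|b-B\|_{H^1}\lsm s^{J-1}$. Moreover, $\|\mathcal U(s,s')\|_{L^2\to L^2}\lsm1/s'$ for $0<s'\le s\le s_0$.
\end{lem}

\begin{proof}
Both choices of $G$ satisfy $G(e^zB,e^zw)=e^{(p+2)\re z}G(B,w)$ for $z\in\C$, and
\begin{equation}\label{eq:G}
|\im(\bar w\pd_{\bar w}G)|\lsm|B|^{\frac p2}|w|G^{\frac12},\qquad|w||\pd_{\bar w}G|\lsm G+|B|^{\frac p2}|w|G^{\frac12}.
\end{equation}
For $G_2$ this is immediate. For $G_1$ it follows from \eqref{eq:H2}, from $p\le2$, and from $G_1\sim|w|^{p+2}$ when $|w|\ge4|B|$.

Let $\cE=\frac12\|w\|_{H^1}^2+g\int G$. We differentiate $\cE$ using \eqref{eq:w} and $\pd_sB=-\cT B-iQB+\vartheta B$. For $G_1$ this is justified as in Lemma \ref{lem:id}, because $\cE$ differs from the modulated energy of $(\phi,|B|^p)$ by a multiple of the mass and by terms affine in $b$. For $G_2$ it is justified by approximation with $H^2$ solutions. Apart from $g'\int G$, there are four contributions.
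\begin{itemize}
\item The operator $-\cT-iQ$ acts on both $B$ and $w$. By homogeneity it changes $\int G$ at the rate $-\frac p2\int G\Delta\phi$. Its total contribution is $O(s^{\delta-1}\cE)$, since $\nabla^2\phi$, $\nabla\Delta\phi$ and $\nabla Q$ are $O(s^{\delta-1})$.
\item The bracket in \eqref{eq:w} changes only $\|w\|_2^2$. By \eqref{eq:G} it contributes $O(\sqrt g\,\cE)$.
\item By homogeneity, the derivative of $G$ with respect to $B$ in the direction $\vartheta B$ is $(p+2)G\re\vartheta-2\re(\overline{\vartheta w}\,\pd_{\bar w}G)$. By \eqref{eq:G} and \eqref{eq:Bb} it contributes $O(s^{\delta-1}\cE)$.
\item In the nonlinear case, by \eqref{eq:H4}, the error $\cR$ contributes $O(s^J\sqrt{g\cE})$.
\end{itemize}
Thus, with the last term absent in the linear case,
\begin{equation}\label{eq:cE}
\Big|\cE'+\frac{2-\al}sg\int G\Big|\lsm s^{\delta-1}\cE+s^{2J-2}.
\end{equation}

In the nonlinear case $\|w\|_{H^1}\to0$, so $\cE/g\to0$. By \eqref{eq:cE},
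\[
(\cE/g)'\le Cs^{\delta-1}\cE/g+Cs^{1-\al}\big(\|w\|_{H^1}^2+s\big).
\]
Gronwall's inequality from $s=0$ gives $\cE/g=o(s^{2-\al})$, that is, $\cE\to0$. We may therefore integrate $\cE'\le Cs^{\delta-1}\cE+Cs^{2J-2}$ from $s=0$. This gives $\cE\lsm s^{2J-1}$ and proves the first assertion.

In the linear case, \eqref{eq:cE} gives $\cE(s)\lsm\cE(s')\lsm(s/s')^2\cE(s)$ for $s'\le s$. Also $\|w\|_{H^1}^2\lsm\cE\lsm s^{-2}\|w\|_{H^1}^2$. Hence $\mathcal U(s,s')$ and its inverse have norm $O(1/s')$ on $H^1$. The linearized flow is Hamiltonian and preserves $\im\int\bar w_1w_2$. By duality, $\mathcal U(s,s')$ has norm $O(1/s')$ on $H^{-1}$, and interpolation gives the bound on $L^2$.
\end{proof}

\subsection{Proof of uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:wave}(3)]
Let $v_1,v_2$ satisfy \eqref{eq:class2}. Put $z=v_1-v_2$ and $v_*=e^{i\phi}B$. With $\cN'$ the real differential of $\cN$,
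\[
i\pd_sz+\frac12\Delta z=g\cN'(v_*)z+f,\qquad f=g\big(\cN(v_1)-\cN(v_2)-\cN'(v_*)z\big).
\]
For $p_1=\min\{p,1\}$ we have $|\cN'(z_1)-\cN'(z_2)|\lsm|z_1-z_2|^{p_1}(|z_1|+|z_2|)^{p-p_1}$. Lemma \ref{lem:w} and the choice of $J$ therefore give
\[
\|f\|_{\frac{p+2}{p+1}}\lsm s^4\|z\|_{p+2},\qquad\|z\|_2+\|z\|_{p+2}\lsm s^6 .
\]
Let $X(s)<\infty$ be the norm of $z$ in $L^\infty(0,s;L^2)\cap L^q(0,s;L^{p+2})$, where $q=4(p+2)/(dp)>2$. Let $z_0$ solve $i\pd_sz_0+\frac12\Delta z_0=f$ with $z_0(0)=0$. By the Strichartz estimates, $\|z_0(s)\|_2\lsm s^4X(s)$.

The difference $z-z_0$ is $O(s^4)$ in $L^2$. It solves the linearization of \eqref{eq:v} at $v_*$ with the source $g\cN'(v_*)z_0$. This linearization is conjugate to that of Lemma \ref{lem:w} by the factor $e^{i\phi}$. Duhamel's formula from $s=0$ gives
\[
\|(z-z_0)(s)\|_2\lsm\int_0^s\tau^{-3}\|z_0(\tau)\|_2\dd\tau\lsm s^2X(s).
\]
A second application of the Strichartz estimates yields
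\[
X(s)\lsm\int_0^sg\|z\|_2\dd\tau+s^4X(s)\lsm sX(s).
\]
So $z=0$ for small $s$, and hence for all $s$.
\end{proof}

\section{Completeness for large initial data}\label{sec:comp}

Let $v\in C((0,\infty);H^1)$ be a nonzero solution of \eqref{eq:v}. We write $\Wa$ for the quadratic Wasserstein distance between nonnegative measures of equal finite mass. It may take the value $+\infty$.

\subsection{A minimization problem on the torus}
Let $\T=\R^d/\kappa\mathbb Z^d$. We recall the periodic form of Brenier's theorem and of Caffarelli's regularity theory \cite{Cor}. The optimal map between two densities on $\T$ is $T=\nabla\psi$, with $\psi$ convex and $\psi-|y|^2/2$ periodic. If the densities are positive and of class $C^{j,\mu}$, $0<\mu<1$, then $\psi$ and its Legendre transform are of class $C^{j+2,\mu'}$ for some $\mu'>0$.

\begin{lem}\label{lem:jko}
Let $\rho\in C^\infty(\T)$ be positive and $h>0$. The functional $\frac12\Wa^2(\rho,\nu)+hP(\nu)$ has a smooth positive minimizer $\nu$. The optimal map $T$ from $\rho$ to $\nu$ is a diffeomorphism, $S=\nabla T$ is symmetric and positive definite, and
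\begin{gather}
\frac p2\int F(\rho)(d-\tr S)\le P(\nu)-P(\rho),\label{eq:mcc}\\
\int\rho\,S:\nabla^2\log\rho\le0 .\label{eq:sign}
\end{gather}
\end{lem}

\begin{proof}
\emph{Step 1: regularity.} A minimizer exists by weak compactness. Its optimality condition is $h\nu^{p/2}=(C-\varphi)_+$, where $\varphi$ is a Lipschitz Kantorovich potential from $\nu$ to $\rho$; see \cite[Chapter 7]{San}. For almost every $y$, the point $T(y)$ minimizes $\frac12\operatorname{dist}(y,\cdot)^2-\varphi$. Hence $\varphi(T(y))\ge\varphi(y)$ and $\nu(T(y))\le\nu(y)$. So $T$ maps almost every point of the open set $O=\{\nu<\min\rho\}$ into $O$. Thus $\int_O\nu\ge\int_O\rho$, which forces $O$ to be empty.

Now $\nu$ is positive and has the regularity of $\varphi$. By the regularity theory and induction, $\nu$, $T$ and $T^{-1}$ are smooth. With $V=\nu^{p/2}$ we have $T^{-1}=\mathrm{id}-\nabla\varphi=\mathrm{id}+h\nabla V$. Therefore
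\begin{equation}\label{eq:MA}
\rho=\nu(T)\det S,\qquad S^{-1}=I+h(\nabla^2V)(T).
\end{equation}

\emph{Step 2: proof of \eqref{eq:mcc}.} By \eqref{eq:MA}, $P(\nu)=\int F(\rho)(\det S)^{-p/2}$. Moreover,
\[
(\det S)^{-p/2}\ge1-\frac p2\log\det S\ge1+\frac p2(d-\tr S).
\]

\emph{Step 3: proof of \eqref{eq:sign}.} Define
\[
\mathcal Lf=S^{-1}:\nabla^2f+(\nabla\log\nu)(T)\cdot\nabla f .
\]
The cofactor matrix of $S$ is divergence free, so $\rho\mathcal Lf=\dv(\rho S^{-1}\nabla f)$. In particular $\int\rho f\mathcal Lf\le0$. Differentiating $\log\det S+\log\nu(T)=\log\rho$ twice gives, with $\mathcal L$ acting on each entry,
\[
\nabla^2\log\rho=\mathcal LS-\Gamma+S\,(\nabla^2\log\nu)(T)\,S,\qquad\Gamma_{jl}=\tr\big(S^{-1}\pd_jS\,S^{-1}\pd_lS\big).
\]
The matrix $\Gamma$ is the Gram matrix of the symmetric matrices $S^{-1/2}\pd_jS\,S^{-1/2}$, so $\Gamma\ge0$. Also $\nabla^2\log\nu\le\frac2p\nabla^2V/V$. Contracting with $\rho S$ and integrating, we obtain
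\[
\int\rho\,S:\nabla^2\log\rho\le\frac2p\int\frac\rho{V(T)}\tr\big(S^3(\nabla^2V)(T)\big).
\]
Each eigenvalue $\mu$ of $S$ satisfies $\mu^3(\mu^{-1}-1)\le\mu^{-1}-1$. By \eqref{eq:MA}, the last trace is therefore at most $(\Delta V)(T)$. Since $T$ sends $\rho$ to $\nu=V^{2/p}$ and $p\le2$, the right side is at most
\[
\frac2p\int V^{\frac2p-1}\Delta V=-\frac2p\Big(\frac2p-1\Big)\int V^{\frac2p-2}|\nabla V|^2\le0 .\qedhere
\]
\end{proof}

\subsection{The virial inequality}

\begin{prop}\label{prop:vir}
Let $m\ge1$, with $m>1$ if $\al=1$, and let $q(s)=m(m-1)s^{-2}$. Let $\theta\ge0$ be continuous and piecewise smooth on $(0,1]$. Assume that $\theta(1)=0$, that $\theta$ is a multiple of $s^m$ near $0$, and that $\fm=q\theta-\theta''$ is a nonnegative measure on $(0,1)$. Then, for every density $\varrho\in L^{1+p/2}(\R^d)$ with the same mass as $\rho$,
\begin{equation}\label{eq:vir}
\int_0^1\theta\big[g(P(\rho)-P(\varrho))-2K\big]\dd s\le\frac12\int\Wa^2(\rho(s),\varrho)\dd\fm(s)+C_{m,\al}|\theta'(1)|P(\varrho).
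\end{equation}
\end{prop}

\begin{proof}
Let $h(s)=s^\al/[m(m-1)+\al(1-\al)]$, so that
\begin{equation}\label{eq:h}
g+h''=qh .
\end{equation}

\emph{Step 1: regularization.} Fix $\ell>0$ and $\kappa\ge1$, and write $\Per f=\sum_{n\in\mathbb Z^d}f(\cdot+\kappa n)$. On $\T$ define
\begin{gather*}
\tilde\rho=\Per\rho_\ell+\kappa^{-d-1},\qquad\tilde\varrho=\Per\varrho_\ell+\kappa^{-d-1},\qquad\tilde\jj=\Per\jj_\ell,\\
\widetilde\Pi=\Per\Big[\Pi_\ell+\frac p2g\big(F(\rho)_\ell-F(\rho_\ell)\big)I\Big],\qquad\mathbf f=\frac p2g\nabla\big[F(\tilde\rho)-\Per F(\rho_\ell)\big].
\end{gather*}
These functions are continuous in $s$ with values in $C^\infty(\T)$. By \eqref{eq:hydro},
\begin{equation}\label{eq:hyd2}
\pd_s\tilde\rho+\dv\tilde\jj=0,\qquad\pd_s\tilde\jj+\dv\widetilde\Pi+\frac p2g\nabla F(\tilde\rho)=\frac14\nabla\Delta\tilde\rho+\mathbf f .
\end{equation}
Jensen's inequality gives $F(\rho)_\ell\ge F(\rho_\ell)$. Together with the Cauchy-Schwarz inequality, this yields
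\begin{equation}\label{eq:Pi}
\tilde\rho\,\widetilde\Pi\ge\tilde\jj\otimes\tilde\jj+\frac14\nabla\tilde\rho\otimes\nabla\tilde\rho,\qquad\int_\T\tr\widetilde\Pi=2K+\al g\big(P(\rho)-P(\rho_\ell)\big).
\end{equation}
Convolution, projection to $\T$ and addition of a common measure do not increase $\Wa$. So $\Wa(\tilde\rho,\tilde\varrho)\le\Wa(\rho,\varrho)$.

As $\kappa\to\infty$ with $\ell$ fixed, $\tilde\rho\to\rho_\ell$ boundedly and pointwise on $\R^d$. Hence
\[
P(\tilde\rho)=\frac2{p+2}\int_{\R^d}\tilde\rho^{\frac p2}\rho_\ell+O(\kappa^{-1})\to P(\rho_\ell),
\]
and likewise $P(\tilde\varrho)\to P(\varrho_\ell)$. Since $\mathbf f=\frac p2g\Per[(\tilde\rho^{p/2}-\rho_\ell^{p/2})\nabla\rho_\ell]$, the Cauchy-Schwarz inequality and \eqref{eq:m1} give
\begin{equation}\label{eq:f}
\int_\T\frac{|\mathbf f|^2}{\tilde\rho}\lsm\frac{g^2}{\ell^2}\int_{\R^d}\big(\tilde\rho^{\frac p2}-\rho_\ell^{\frac p2}\big)^2\rho_\ell\to0 .
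\end{equation}
These quantities are bounded uniformly in $\kappa$ on compact time intervals.

\emph{Step 2: a differential inequality.} The function
\[
w(s)=\min_\nu\Big[\frac12\Wa^2(\tilde\rho(s),\nu)+h(s)P(\nu)\Big]
\]
is continuous, and $0\le w\le hP(\tilde\rho)$. Fix $s_1>0$, and let $\nu,T,S$ be given by Lemma \ref{lem:jko} at time $s_1$. Let $X(s,y)$ be the flow of $\tilde\jj/\tilde\rho$, lifted to $\R^d$, with $X(s_1,y)=y$. It sends $\tilde\rho(s_1)$ to $\tilde\rho(s)$. Therefore the $C^2$ function
\[
w_1(s)=\frac12\int_\T|X(s,y)-T(y)|^2\tilde\rho(s_1,y)\dd y+h(s)P(\nu)
\]
satisfies $w_1\ge w$, with equality at $s_1$. Let $\Sigma=\widetilde\Pi-\tilde\jj\otimes\tilde\jj/\tilde\rho-\frac14\nabla^2\tilde\rho$. By \eqref{eq:hyd2}, at time $s_1$,
\[
\tilde\rho\,\pd_s^2X=-\dv\Sigma-\frac p2g\nabla F(\tilde\rho)+\mathbf f .
\]
Integrating by parts against the periodic field $y-T(y)$, we find
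\[
w_1''(s_1)=\int\tr\widetilde\Pi-\int S:\Sigma+\frac p2g\int F(\tilde\rho)(d-\tr S)+\int(y-T)\cdot\mathbf f+h''P(\nu).
\]
By \eqref{eq:Pi}, $\Sigma\ge-\frac14\tilde\rho\nabla^2\log\tilde\rho$. Hence $\int S:\Sigma\ge0$ by \eqref{eq:sign}. Now use \eqref{eq:mcc}, \eqref{eq:h} and $hP(\nu)\le w$. We see that $w_1''(s_1)$ is at most the value at $s_1$ of the continuous function
\[
\Xi=\int\tr\widetilde\Pi-gP(\tilde\rho)+qw+\mathcal Y,\qquad\mathcal Y=\Big(2w\int\frac{|\mathbf f|^2}{\tilde\rho}\Big)^{1/2}.
\]
A continuous function is concave if at every point it is touched from above by a $C^2$ function with nonpositive second derivative there. Applying this to $w$ minus a second primitive of $\Xi$, we conclude that $w''\le\Xi$ in distributions on $(0,\infty)$.

\emph{Step 3: integration.} For small $\tau>0$, let $\theta_\tau=\theta-c_\tau(s^{1-m}-s^m)$ on $[\tau,1]$, where $c_\tau=O(\tau^{2m-1})$ is chosen so that $\theta_\tau(\tau)=0$. Extend $\theta_\tau$ by zero. On $(\tau,1)$ we have $q\theta_\tau-\theta_\tau''=\fm$, so $0\le\theta_\tau\le\theta$ by the maximum principle. On $(0,\infty)$,
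\[
\theta_\tau''=q\theta_\tau-\fm+\theta_\tau'(\tau)\delta_\tau+|\theta_\tau'(1)|\delta_1 .
\]
Test $w''\le\Xi$ with $\theta_\tau$, and drop the boundary terms, which are nonnegative. Using $\tilde\varrho$ as a competitor in the definition of $w$, we get
\[
\int\theta_\tau\Big[gP(\tilde\rho)-\int\tr\widetilde\Pi-\mathcal Y\Big]\dd s\le\int w\dd\fm\le\frac12\int\Wa^2(\rho,\varrho)\dd\fm+P(\tilde\varrho)\int h\dd\fm .
\]
By \eqref{eq:h},
\[
\int h\dd\fm=\int g\theta_\tau\dd s+h(\tau)\theta_\tau'(\tau)+h(1)|\theta_\tau'(1)| .
\]
Let $\kappa\to\infty$ and then $\ell\to0$, using Step 1. Finally let $\tau\to0$. Here $h(\tau)\theta_\tau'(\tau)=O(\tau^{\al+m-1})\to0$. Dominated convergence applies, because $g\theta$ is integrable and $K/g+P(\rho)$ is nondecreasing by \eqref{eq:energy}. This proves \eqref{eq:vir}.
\end{proof}

\subsection{Decay of the excess energy}
Let $k=K/g$. By \eqref{eq:energy},
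\begin{equation}\label{eq:mono}
s\,(k+P(\rho))'=(2-\al)k .
\end{equation}
This is the pseudo-conformal monotonicity used by Tsutsumi-Yajima \cite{TY}. In particular $k$ and $P(\rho)$ are bounded on $(0,1]$, and
\[
D(s):=\int_0^s\sqrt{2K}\dd s'<\infty .
\]
Since $\int|\jj|^2/\rho\le2K$, the continuity equation gives $\Wa(\rho(s),\rho(s'))\le|D(s)-D(s')|$; see \cite[Theorem 8.2.1]{AGS}. So, as in \cite{CCH}, $\rho(s)$ converges narrowly as $s\to0$ to a measure $\rho_0$ of the same mass. By lower semicontinuity, $\Wa(\rho(s),\rho_0)\le D(s)$, $\rho_0\in L^{1+p/2}$, and
\[
\cG(s):=k(s)+P(\rho(s))-P(\rho_0)\ge0 .
\]
The function $\cG$ is nondecreasing. By \eqref{eq:mono} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:D}
\int_0^sk\,\frac{\mathrm ds'}{s'}\le\cG(s),\qquad D(s)^2\le\frac2\al s^\al\cG(s).
\end{equation}

For $0<n\le2$ and $0<\tau<1/2$, we use the test function
\begin{equation}\label{eq:theta}
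\theta(s)=\min\big\{s^{1-n},\tau^{1-n}(s/\tau)^m\big\}-s^m,\qquad m=\max\{n,1\}.
\end{equation}
It satisfies $|\theta'(1)|=m+n-1\le3$ and
\[
\fm=(m+n-1)\tau^{-n}\delta_\tau+n(1-n)_+\,s^{-1-n}\mathbf 1_{(\tau,1)}\dd s .
\]

\begin{prop}\label{prop:decay}
If $0<\beta<\min\{\al,\frac{2-\al}3\}$, then $\cG(s)\lsm s^\beta$ on $(0,1]$.
\end{prop}

\begin{proof}
Fix $0<\beta_1<\min\{\al,\frac{2-\al}3\}$, and let $0<\beta\le\beta_1$ and $n=\al+\beta$. In this proof $C_0$ denotes constants depending only on $\al$, while $C$ may also depend on $\beta$ and $v$. Set
\[
I(\tau)=\int_\tau^1s^{-1-\beta}\cG\dd s,\qquad I_k(\tau)=\int_\tau^1s^{-1-\beta}k\dd s,\qquad I_D(\tau)=\int_\tau^1s^{-1-n}D^2\dd s .
\]
Apply \eqref{eq:vir} with \eqref{eq:theta} and $\varrho=\rho_0$. The integrand on the left is $\theta g(\cG-3k)$. The term $-s^m$ in $\theta$ contributes a bounded amount. On $(0,\tau)$ we use $\cG\ge0$ and \eqref{eq:D}. This gives
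\[
I\le3I_k+\frac{n(1-n)_+}2I_D+C_0\tau^{-\beta}\cG(\tau)+C .
\]
By \eqref{eq:mono} and an integration by parts, $I_k\le\frac\beta{2-\al}I+C$. Another integration by parts, with $(D')^2=2gk$, gives
\[
I_D\le\frac{D(\tau)^2}{n\tau^n}+\frac2n\int_\tau^1s^{-n}DD'\dd s\le C_0\tau^{-\beta}\cG(\tau)+\frac12I_D+\frac4{n^2}I_k .
\]
Combining these bounds and using $\tau^{-\beta}\cG(\tau)=-\tau I'(\tau)$, we obtain
\[
c(\beta)I\le-C_0\tau I'+C,\qquad c(\beta)=1-\frac\beta{2-\al}\Big(3+\frac{4(1-n)_+}n\Big).
\]
Explicitly,
\[
c(\beta)=1-\frac{3\beta}{2-\al}\quad\text{if }n\ge1,\qquad c(\beta)=\frac{(\al-\beta)(2-n)}{(2-\al)n}\quad\text{if }n<1 .
\]
So $c(\beta)$ is bounded below by a positive constant on $(0,\beta_1]$. There are therefore $\mu>0$, independent of $\beta\in(0,\beta_1]$, and a constant $C'$ such that
\[
-\tau(I-C')'\ge2\mu(I-C'),\qquad0<\tau<1/2 .
\]
Either $I\le C'$ everywhere, or $I(\tau)\gtrsim\tau^{-2\mu}$ as $\tau\to0$.

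Suppose that $\cG\lsm s^{\beta-\mu}$ is already known. Then $I(\tau)\lsm\tau^{-\mu}$, which excludes the second alternative. So $I$ is bounded, and the monotonicity of $\cG$ gives $\cG\lsm s^\beta$. Starting from the boundedness of $\cG$, we reach $\beta=\beta_1$ in finitely many steps.
\end{proof}

\subsection{Convergence of the amplitude and of the phase}

\begin{proof}[Proof of Theorem \ref{thm:comp}(1)]
Let $0<\tau<1/2$, and let $\varrho$ be either $\rho(\tau)$ or $\frac12(\rho(\tau)+\rho_0)$. In both cases $P(\varrho)\lsm1$ and $\Wa^2(\rho(\tau),\varrho)\le D(\tau)^2\lsm\tau^{\al+\beta}$. Take $n=2$ in \eqref{eq:theta}. By Proposition \ref{prop:decay}, \eqref{eq:D} and a dyadic decomposition,
\[
\int_0^1\theta g\dd s\sim\tau^{\al-2},\qquad\int_0^1\theta gk\dd s\lsm\tau^{\al-2+\beta}.
\]
Since $P(\rho(s))\ge P(\rho_0)-k(s)$, the inequality \eqref{eq:vir} gives
\[
P(\rho_0)-P(\varrho)\le C(\tau^\beta+\tau^{2-\al})\le C\tau^\beta .
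\]
The first choice of $\varrho$ yields $k(\tau)=\cG(\tau)+P(\rho_0)-P(\rho(\tau))\lsm\tau^\beta$. The second yields
\[
\frac{P(\rho(\tau))+P(\rho_0)}2-P\Big(\frac{\rho(\tau)+\rho_0}2\Big)\le\frac12\cG(\tau)+C\tau^\beta\lsm\tau^\beta .
\]
Let $A=\sqrt{\rho_0}$. By \eqref{eq:H1} we have proved
\begin{equation}\label{eq:final}
k(s)+\int H(|v(s)|^2,A^p)\lsm s^\beta,\qquad0<s\le1 .
\end{equation}
This is \eqref{eq:amp}, and it implies that $|v|\to A$ in $L^{p+2}$. Since $\|v\|_2=\|A\|_2$, the convergence also holds in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}(2)]
Now $\al>4/5$, so we can choose $\beta$ with $2(1-\al)<\beta<(2-\al)/3$. Let $\ell=g^{-1/2}$. By \eqref{eq:final}, $\ell\|\nabla v\|_2\lsm s^{\beta/2}$. The function $\tilde v(s)=v(s)_{\ell(s)}$ satisfies
\begin{align*}
i\pd_s\tilde v-gA^p\tilde v={}&-\frac12\Delta v_\ell+i\ell'\pd_\ell v_\ell+g(|v|^p-A^p)v\\
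&+g\big[\cN(v)_\ell-\cN(v)\big]+gA^p(v-v_\ell).
\end{align*}
By \eqref{eq:m2} with $r=1$, and since $1/s\le g$, the first two terms are $O(gs^{\beta/2})$ in $L^2$. By \eqref{eq:H4} and \eqref{eq:final}, the third has the same bound in $L^{(p+2)/(p+1)}$. Define $q\in[1,2]$ by $\frac1q=\frac12+\frac p{p+2}$. The $L^q$ norm of the last two terms is at most
\[
Cg\big(\|v\|_{p+2}^p+\|A\|_{p+2}^p\big)\ell\|\nabla v\|_2\lsm gs^{\beta/2}.
\]
Since $\pd_s[\Lambda(1/s)]=-g$, we conclude that
\[
\big\|\pd_s\big(e^{-i\Lambda(1/s)A^p}\tilde v\big)\big\|_{L^1+L^2}\lsm s^{\al-2+\frac\beta2},
\]
which is integrable at $s=0$. Also $\|v-\tilde v\|_2\to0$. Hence $e^{-i\Lambda(1/s)A^p}v(s)$ converges in $L^1+L^2$ to a limit, which we call $\overline W$. By part (1), $|W|=A$. The convergence therefore holds weakly in $L^2$ with equal norms, and so strongly. This says that $\|u(t)-u_W(t)\|_2\to0$.

Conversely, any $W$ with this property satisfies $|W|=A$, and is then the limit of $e^{i\Lambda(t)A^p}a(t)$. So $W$ is unique.
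\end{proof}

\appendix

\section{Examples of final data}\label{app}

\begin{lem}\label{lem:S}
Let $f$ be a Schwartz function and $n\ge2$. There is a Lipschitz function $\la:\R^d\to[0,1]$ such that $\{\la>0\}=\{f\ne0\}$, $\la\gtrsim|f|$, $|\nabla^jf|\lsm\la^{-j}|f|$ on $\{f\ne0\}$ for $j\le n$, and
\[
\int_{f\ne0}|f|^\mu\la^{-\nu}<\infty\qquad\text{whenever }\mu\ge2\text{ and }\nu<\mu+1 .
\]
\end{lem}

\begin{proof}
Let $\la_0=0$ where $f=0$, and elsewhere let
\[
\la_0^{-1}=1+\sum_{j=1}^n\Big(\frac{|\nabla^jf|}{|f|}\Big)^{1/j}+|f|^{-\frac1{n+1}}\lsm|f|^{-1}.
\]
If $f(y)\ne0$ and $|z-y|\le c\la_0(y)$ with $c$ small, Taylor's formula gives $|f(z)|\ge\frac12|f(y)|$ and $|\nabla^jf(z)|\lsm|f(y)|\la_0(y)^{-j}$ for $j\le n$. So $\la_0(z)\gtrsim\la_0(y)$. The Lipschitz function $\la(y)=\inf_z(\la_0(z)+|y-z|)$ is therefore comparable to $\la_0$.

For the integral we may assume that $\mu\le\nu<\mu+1$. We have $\la^{-1}\lsm|\nabla f|/|f|+|f|^{-1/2}$, and $|f|^{\mu-\nu/2}$ is integrable. It remains to bound $\int|f|^{\mu-\nu}|\pd_jh|^\nu$ for $h=\re f$ and $h=\im f$. Let $G_\ep(x)=\int_0^x(\ep+|x'|)^{\mu-\nu}\dd x'$. Since $\nu-\mu<1$, $G_\ep(h)$ is bounded uniformly in $\ep>0$. Thus
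\[
\int(\ep+|f|)^{\mu-\nu}|\pd_jh|^\nu\le\int G_\ep'(h)|\pd_jh|^\nu=-(\nu-1)\int G_\ep(h)|\pd_jh|^{\nu-2}\pd_j^2h\lsm1 .
\]
Let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
(1) Take $\la=1$. The bound $|\nabla W|\lsm|W|$ and $W\in L^2$ imply $W\in H^1\cap L^\infty$.

(2) Take $\la$ from Lemma \ref{lem:S} with $n=\max\{N,2M+3\}$. The derivative bounds on $W$ and $|W|$ follow from the chain rule. By the lemma, \eqref{eq:adm} holds for small $\ep$ if
\[
2<2m+1\qquad\text{and}\qquad\frac4\al-2<2m\Big(1+\frac2d\Big)+1 .
\]
The first inequality holds since $m\ge1$, and the second is the stated condition on $p$. If $m\ge N+1$, then $\la^{-N}|W|\lsm|f|$, so $W$ is regular.

(3) We use Kateb's theorem \cite{Kat}: if $\mu>1$ and $0<r<\mu+\frac12$, then $\||h|^\mu\|_{H^r}\lsm\|h\|_\infty^{\mu-1}\|h\|_{H^r}$ for real $h$. Since $|z|^\mu=c_\mu\int_0^{2\pi}|\re(e^{i\varphi}z)|^\mu\dd\varphi$, the same bound holds for complex $h$. Taking $\mu=1+p/2$ gives $|W|^{1+p/2}\in H^r$. The hypothesis on $r$ implies $r>1$ and $p>4/(3d)$, so Theorem \ref{thm:wave}(2) applies.
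\end{proof}

\end{document}
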